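\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\mathbf{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{On digits of powers beyond Korobov's range}
\author{Claude}
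\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a fixed prime. By a 1972 theorem of Korobov, exponential sums with $g^n$, $n\le N$, modulo $q^\gamma$ have cancellation when $\log N\ge\gamma^{2/3+\eps}$. We obtain cancellation when $\log N\ge\gamma^{1/2+\eps}$, for almost all $\gamma$. As a consequence, for almost all $n$, strings of digits are equidistributed among the $(\log n)^{2-\eps}$ rightmost $q$-ary digits of $g^n$, and, for odd $q$, of the Mersenne number $2^n-1$. The previous exponent was $3/2$. The proof uses entropy inequalities and the Subspace Theorem in place of Vinogradov's mean value theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Kerr, M\'erai and Shparlinski~\cite{KMS} have shown that the $q$-ary digits of the Mersenne numbers $2^p-1$, $p\le X$, are equidistributed on positions up to $(\log X)^{3/2-\eps}$ from the right. Much more is expected. Dupuy and Weirich~\cite{DW}, extending a question of Erd\H{o}s~\cite{Erd}, conjecture that all the digits of $2^n$ in an odd prime base are asymptotically equidistributed. For what is known about the full expansion, see~\cite{Ste,Yu}.

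The exponent $3/2$ does not come from the primes. Let $q$ be a prime, let $g\ge2$ be an integer with $q\nmid g$, and put
$$
S_\gamma(a;N)=\sum_{n=1}^N\e(ag^n/q^\gamma),\qquad \e(x)=\exp(2\pi ix).
$$
For odd $q\nmid a$ and $N\le q^{\gamma/2}$, Korobov~\cite[Theorem~4]{Kor} deduced from Vinogradov's mean value theorem that
$$
S_\gamma(a;N)\ll N\exp\left(-c(\log N)^3/\gamma^2\right).
$$
This is nontrivial only if $\log N\gg\gamma^{2/3}$, that is, if $\gamma\ll(\log N)^{3/2}$. As far as we know, cancellation has not been established in a wider range, even on average over $\gamma$. Sum-product estimates in the style of~\cite{BGK} and differencing methods need much longer sums, see Vandehey~\cite{Van}. For multiplicative characters the analogous problem is governed by zeros of $L$-functions, for which a zero-free half-plane has been announced~\cite{OAI}, but we know no way to apply this to $S_\gamma(a;N)$.

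Here we replace $2/3$ by $1/2$ for almost all $\gamma$, and hence $3/2$ by $2$ for the digits. The argument has three parts.
\begin{itemize}
\item If the sums are large, a sum of many independent random powers of $g$ has entropy noticeably below the maximum. This rests on a large values estimate, Proposition~\ref{prop:large}.
\item Such a deficiency is impossible if the powers can also be multiplied by the terms of a long arithmetic progression, Proposition~\ref{prop:top}.
\item Varying $n$ and $\gamma$ supplies a dense set of multipliers $g^iq^j$. By the Subspace Theorem, short sums of these cover a long progression, Lemma~\ref{lem:cover}.
\end{itemize}

Our main tool is the variational Lemma~\ref{lem:var}. Comparing a minimiser with its sums and fibres is the method of Gowers, Green, Manners and Tao~\cite{GGMT}. Raghavan~\cite{Rag} used it to produce random variables of polynomial growth in any abelian group, and Cohen and Zakharov~\cite{CZ} treated moderate doubling in $\mathbb F_2^n$. We apply it to functionals built from random linear forms.

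\subsection{Statement of results}
Throughout, the prime $q$ and the integer $g\ge2$ with $q\nmid g$ are fixed.

\begin{theorem}\label{thm:main}
Fix $\eps,\alpha>0$ and an integer $f\ge2$ multiplicatively independent of $g$. There is a constant $C>0$ with the following property. If $\gamma$ is sufficiently large, $w=\lceil C\log\gamma\rceil$ and
$$
\log N\ge\gamma^{1/2+\eps},
$$
then for every integer $a$ with $q\nmid a$ we have
$$
\frac1w\sum_{j=0}^{w-1}\left|S_\gamma(af^j;N)\right|\le\alpha N .
$$
\end{theorem}

If $q\nmid f$, this gives cancellation in double sums with $g^nf^j$ for every large $\gamma$. If $f=q$, then $S_\gamma(aq^j;N)=S_{\gamma-j}(a;N)$, and splitting $[1,R]$ into short intervals gives the following.

\begin{cor}\label{cor:avg}
Fix $\eps>0$. If $R\to\infty$ and $R\le(\log N)^{2-\eps}$, then, uniformly over $a$ with $q\nmid a$,
$$
\sum_{\gamma\le R}|S_\gamma(a;N)|=o(RN).
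$$
\end{cor}

We now turn to digits, whose positions are numbered from the right, starting with zero. Let $\sigma$ be a string of $k$ digits in base $q$. Consider the pairs $(n,r)$ with $n\le N$ and $k-1\le r<R$ such that $g^n-1$ has $\sigma$ on positions $r,\ldots,r-k+1$. Let $A_r$ count these pairs for a given $r$, and let $B_n$ count them for a given $n$.

\begin{theorem}\label{thm:dig}
Fix $\eps>0$ and $\sigma$. If $R\to\infty$ and $R\le(\log N)^{2-\eps}$, then
\begin{align*}
A_r&=(q^{-k}+o(1))N&&\text{for all but $o(R)$ positions $r<R$},\\
B_n&=(q^{-k}+o(1))R&&\text{for all but $o(N)$ exponents $n\le N$}.
\end{align*}
The same holds for $g^n$, and, with $10$ in place of $q$, for the decimal digits of $2^n$ and $2^n-1$.
\end{theorem}

We note two limitations. Unlike~\cite{KMS,Kor}, we do not treat each individual position. Also our saving is ineffective and too weak for Vaughan's identity, so Theorem~\ref{thm:dig} concerns integer exponents and does not cover prime exponents.

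\section{Preliminaries}

\subsection{Notation}
From now on logarithms and entropies are to base $q$, and $\gamma$ is large. Implied constants may depend on $f,g,q$ and on parameters described as fixed. We write $\nu_q$ for the $q$-adic valuation and $\|x\|$ for the distance from $x$ to $\Z$. We put $G=\Z/q^\gamma\Z$ and denote reduction modulo $q^\lambda$ by $\pi_\lambda$.

Let $j_0$ be the least integer with $2^{j_0}\ge\gamma^{40}$, and put
$$
t=40j_0\asymp\log\gamma,\qquad J=\gamma^{44}.
$$
The notation $x\lesssim y$ means $x\le y+O(\gamma^{-2})$. Such errors arise when a distribution is changed by $O(\gamma^{-10})$ in total variation.

\subsection{Entropy of sums}
A \emph{variable} is a random element $U$ of a finite abelian group, usually $G$, together with some discrete \emph{side information}. The entropy $H$ and the mutual information $I$ are always conditional on the side information of the variables involved. Distinct variables, with their side information, are independent unless a joint distribution is specified.

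Appending $Z$ to the side information gives a \emph{refinement} $(U\mid Z)$ of $U$. Translation by a function of the side information does not affect entropies. We write $U^{*m}$ for the sum of $m$ independent copies of $U$, each with its own side information. Our basic quantity is
$$
h(U,Y)=H(U+Y)-H(Y)=I(U;U+Y).
$$

\begin{lemma}\label{lem:ent}
The following statements hold.
\begin{itemize}
\item[(i)] $H(U)-H(Y)\le h(U,Y)\le H(U)$. Moreover, $h(U,Y)$ does not increase if we refine $U$, remove an independent summand from $U$, add one to $Y$, or apply a homomorphism to both.
\item[(ii)] $h(U,Y)\le h(U+V,Y)\le h(V,Y)+\min\{h(U,Y),h(U,V)\}$.
\item[(iii)] $h(U,U^{*m})\le H(U^{*m})/m$.
\item[(iv)] If $A,B$ have any joint distribution and common side information, then
$$
h(A+B,U+V)+h\bigl((A\mid A+B),(U\mid U+V)\bigr)\le h(A,U)+h(B,V).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from data processing and the fact that conditioning reduces entropy. Part (ii) follows from (i) and the identity $h(U+V,Y)=h(V,Y)+h(U,V+Y)$. By (i) the increments of $H(U^{*m})$ do not increase, which gives (iii). Finally,
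\begin{align*}
H(A+U)+H(B+V)&\ge H(A+B+U+V)\\
&\qquad+H(A+U\mid A+B,U+V).
\end{align*}
Subtracting $H(U)+H(V)=H(U+V)+H(U\mid U+V)$ gives (iv).
\end{proof}

We use parts (i)--(iii) without comment. We also use that
\begin{equation}\label{eq:indep}
\sum_{k=1}^M I(W_k;Z)\le H(Z)\qquad\text{if $W_1,\ldots,W_M$ are independent.}
\end{equation}
The \emph{deficiency} of a random element $p$ of a finite set $\cP$ is $D=\log\#\cP-H(p)$. For $\cE\subseteq\cP$ we have
\begin{equation}\label{eq:def}
\Pr(p\in\cE)\ge1/2\quad\Longrightarrow\quad\#\cE\ge q^{-2D-2}\#\cP .
\end{equation}

\subsection{Sums of $S$-units}
The following consequence of the Subspace Theorem is due to Evertse~\cite[Corollary~1]{Ev}.

\begin{lemma}\label{lem:Ev}
Fix $r\ge2$, $0\le d<1$ and a finite set $S$ of primes. Let $x_1,\ldots,x_r$ be integers with greatest common divisor $1$, with sum $0$, and with no vanishing nonempty proper subsum. Then
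$$
\prod_{i=1}^r\Bigl(|x_i|\prod_{p\in S}|x_i|_p\Bigr)\gg\max_i|x_i|^d .
$$
\end{lemma}

With $f$ as in Theorem~\ref{thm:main}, put $\cU_w=\{g^if^j:0\le i,j<w\}$.

\begin{lemma}\label{lem:cover}
Fix $c,\kappa,A>0$. There is $C$ such that the following holds for large $\gamma$ and $w=\lceil C\log\gamma\rceil$. If $\cJ\subseteq\cU_w$ and $\#\cJ\ge cw^2$, there are integers $\xi_0$ and $1\le\xi_1\le(fg)^w$ such that each number $\xi_0+\xi\xi_1$, with $\xi\in\Z$ and $|\xi|\le\gamma^A$, is a sum of at most $\gamma^\kappa$ elements of $\cJ$.
\end{lemma}

\begin{proof}
For $\cI\subseteq\cJ$ put $\cH(\cI)=\max\cI/\gcd\cI$. By multiplicative independence,
$$
\log\cH(\{g^if^j,g^{i'}f^{j'}\})\gg|i-i'|+|j-j'|.
$$
So we can greedily select $\cI_0\subseteq\cJ$ with $\#\cI_0\asymp C^2$ in which every pair has $\cH\ge\gamma^A$. Choose $\cI\subseteq\cI_0$, with $r=\#\cI\ge2$, to minimise $Z=\cH(\cI)^{1/r}$. Comparison with $\cI_0$ gives $Z\le\gamma^{O(1/C)}$. We fix $C$ so large that $Z\le\gamma^{\kappa/5}$. Note that $Z\to\infty$.

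The lattice of $(c_u)\in\Z^{\cI}$ with $\sum c_uu=0$ has rank $r-1$ and covolume $O(Z^r)$. Take a nonzero vector of it and a minimal vanishing subsum of its nonzero terms, supported on $\cI'$. Apply Lemma~\ref{lem:Ev} to these terms divided by their greatest common divisor $\Delta$, with $S$ the set of prime divisors of $fg$. The $S$-part of $\Delta$ divides $\gcd\cI'$ times the product of the $S$-parts of the $c_u$, so
$$
\prod_{u\in\cI'}|c_u|\gg\cH(\cI')^{1-1/r}\ge Z^{(1-1/r)\#\cI'}.
$$
Thus the first minimum of the lattice is $\gg Z^{1-1/r}$. By Minkowski's second theorem, the last is $\ll Z^{r-(r-2)(1-1/r)}\le Z^3$.

Put $\xi_1=\gcd\cI$. If $|\xi|\le\gamma^A\le\cH(\cI)$, the hyperplane $\sum c_uu=\xi\xi_1$ meets the unit ball and contains a coset of the lattice. So it has an integer point with all $|c_u|\le\lfloor Z^4\rfloor$. Now add $\lfloor Z^4\rfloor$ to every $c_u$.
\end{proof}

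\subsection{Fractional parts of geometric progressions}
We call an integer $b>1$ \emph{admissible} if $b\equiv1\pmod{q^2}$, and then put
$$
\Gamma=4\nu_q(b-1)^2 .
$$
The next lemma adapts an argument of Konyagin~\cite{Kon}.

\begin{lemma}\label{lem:gap}
If $b$ is admissible and $z\in G$ has additive order $q^\ell$ with $\ell\ge\Gamma$, then $\|b^nz/q^\gamma\|\ge\gamma^{-10}$ for some $0\le n<2\gamma^8$.
\end{lemma}

\begin{proof}
Otherwise there are $y_n\equiv b^nz/q^\gamma\pmod1$ with $|y_n|<\gamma^{-10}$ in this range. Apply the pigeonhole principle to the first $\gamma$ Taylor coefficients at $1$ of polynomials with coefficients $0,1$. This gives a monic polynomial $P$ of degree less than $\gamma^3$, with coefficients $0,\pm1$ and $P(0)\ne0$, divisible by $(x-1)^\gamma$.

Let $T$ be the shift operator and $1\le k\le\gamma^3$. Since $q^\gamma\mid P(b^k)$, the terms of $P(T^k)y$, where defined, are integers of modulus less than $1$, so they vanish. Extend $y$ to $\Z$ by $P(T)y=0$. Then $P(T^k)y=0$ identically. Hence for each root $\zeta$ of the minimal polynomial $Q\in\Z[x]$ of $y$, all the $\zeta^k$ are roots of $P$. So $Q$ is a product of cyclotomic polynomials. Let $D=\deg Q$, and let $\mu$ be the multiplicity of the root $1$.

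The determinant $\Delta=\det(y_{i+j})_{0\le i,j<D}$ is nonzero. Each row minus $b$ times the preceding row is integral, so $|\Delta|\ge q^{-\ell}$. Hadamard's inequality gives $D\le\ell/\log\gamma$. For $r>1$ the cyclotomic values satisfy $\Phi_r(b)\equiv\Phi_r(1)\not\equiv0\pmod{q^2}$. Since $q^\ell\mid Q(b)$, we get $\ell\le\mu\nu_q(b-1)+D$, and so $\mu\ge\sqrt\ell\ge4$.

Give the space of real sequences annihilated by $Q(T)$ the Euclidean norm on $[0,\gamma^8)$. Restriction to $[0,D)$ is a contraction. The sequences $T^iy$, $i<D$, have norm at most $1$, so $|\Delta|$ is at most the product of the singular values of this restriction. If a polynomial $\sum_{k<\mu}c_k(n/\gamma^8)^k$ has norm $1$, Lagrange interpolation at $\mu$ equally spaced points gives $\sum|c_k|\le O(1)^\mu$. If also $c_k=0$ for $k<\mu/2$, its restriction has norm at most $\gamma^{-\mu}$. Therefore $\mu\lfloor\mu/2\rfloor\log\gamma\le\ell$, a contradiction.
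\end{proof}

For a variable $U$ with independent copies $U_n$, put
$$
\Sigma_jU=\sum_{0\le n<2^j}b^nU_n .
$$

\begin{cor}\label{cor:gap}
Let $b$ be admissible, $0\le\lambda\le\gamma-\Gamma$, and let $Z$ be uniform on $q^{\lambda+\Gamma}G$. If $H(\pi_\lambda U)>1$, the total variation distance between $\Sigma_{j_0}U$ and $\Sigma_{j_0}U+Z$ is at most $q^{-\gamma}$, on average over the side information.
\end{cor}

\begin{proof}
Let $U',U''$ be copies of $U$ that are conditionally independent given the same side information. By Fano's inequality, $\pi_\lambda U'\ne\pi_\lambda U''$ with probability at least $\gamma^{-2}$. Suppose that $x\mapsto\e(ax/q^\gamma)$ is nontrivial on $q^{\lambda+\Gamma}G$. On that event $a(U'-U'')$ has order at least $q^\Gamma$. Apply Lemma~\ref{lem:gap} to each block of $2\gamma^8$ consecutive $n$. The mean square of the corresponding Fourier coefficient of $\Sigma_{j_0}U$ is then
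$$
\prod_{n<2^{j_0}}\E\cos\bigl(2\pi b^na(U'-U'')/q^\gamma\bigr)\le\exp(-\gamma^{10}).
$$
Fourier inversion completes the proof.
\end{proof}

\subsection{A variational lemma}
Let $b$ be a unit of $G$, and let $c=b^n$ with $0\le n\le2^{j_0}$. For a variable $U$ with independent copies $U_1,U_2$, put
$$
U^+=U_1+cU_2,\qquad U^-=(U_1\mid U^+).
$$
A nonnegative function $\phi$ of variables is an \emph{$\eta$-gauge} if, for all such $c$,
$$
\phi(U^+)+\phi(U^-)\le2\phi(U)+\eta\qquad\text{whenever }\phi(U)\le1/2 .
$$
For example, every positive multiple of $H$ is a $0$-gauge.

\begin{lemma}\label{lem:var}
Let $\phi,\psi$ be $\eta$-gauges with $0<\eta\le(20j_0)^{-2}$, and suppose that refinement does not increase $\psi$. If $\phi(U_0),\psi(U_0)\le1/100$ for some $U_0$, then there is $U$ with
$$
\phi(U)\le1/2\qquad\text{and}\qquad\psi(\Sigma_{j_0}U)\le1/4 .
$$
\end{lemma}

\begin{proof}
Put
$$
\Psi_j=\inf_U\left(\phi(U)+\sqrt{\psi(\Sigma_jU)}\right),
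$$
so $\Psi_0\le0.11$. It suffices to show that $\Psi_{j+1}\le\Psi_j+4\sqrt\eta$ whenever $j<j_0$ and $\Psi_j\le0.31$.

Let $U$ attain $\Psi_j$ to within $\eta$, and take $c=b^{2^j}$. Write $x=\psi(\Sigma_jU)$ and $x_\pm=\psi(\Sigma_j(U^\pm))$. We have $\Sigma_j(U^+)=(\Sigma_jU)^+=\Sigma_{j+1}U$, while $\Sigma_j(U^-)$ refines $(\Sigma_jU)^-$. Hence
$$
x_++x_-\le2x+\eta .
$$
Testing the infimum at $U^+$ and $U^-$, and using that $\phi$ is a gauge, gives
$$
\sqrt{x_+}+\sqrt{x_-}\ge2\sqrt x-3\eta .
$$
Together these yield
$$
(\sqrt{x_+}-\sqrt x)^2+(\sqrt{x_-}-\sqrt x)^2\le\eta+6\eta\sqrt x\le9\eta .
$$
Thus $\Psi_{j+1}\le\phi(U)+\sqrt{x_+}\le\Psi_j+\eta+3\sqrt\eta$.
\end{proof}

\subsection{Random linear forms}
For $t\le i\le3t$, let $\rho_i$ be the law of $\lfloor2^{i/2}\mathcal N\rfloor$, where $\mathcal N$ is a standard Gaussian conditioned on $|\mathcal N|\le t$. It is supported on $[-2^{2t},2^{2t}]$. The letters $\theta,\theta'$ denote independent integers with law $\rho_{2t}$, always included in the side information.

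\begin{proposition}\label{prop:forms}
Let $b$ be admissible, $0\le\lambda\le\gamma$, $M\le\gamma^2$ and $v\ge100$. Let $W,Y$ be variables with $H(\pi_\lambda W)\ge v$, and let $\bW=(W_1,\ldots,W_M)$ consist of independent copies of $W$.
\begin{itemize}
\item[(a)] Suppose that $H(\xi\cdot\bW)\le Mv/t^4$ for all integer vectors $\xi\in[-2^{2t},2^{2t}]^M$, and that $h(\theta b^jW,Y)\le v/(tM)$ for $0\le j<J$. Then
$$\gamma-\lambda\le\Gamma+25H(Y)+2.$$
\item[(b)] Suppose that $M\ge t^4\gamma/v$ and that $h(\theta\theta'b^jW,Y)\le v/M^5$ for $0\le j<2J$. Then
$$\gamma-\lambda\le\Gamma+H(Y)+v.$$
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $\lambda\le\gamma-\Gamma$. The first hypothesis of (a) holds trivially in (b).

For $0\le r\le t^2$, let $\cL_r$ be a list of independent random vectors: $r$ with each law $\rho_i^M$, and $r$ uniform on $\{0,1\}^M$. It has at most $3t^3$ members. All coefficient vectors below belong to the side information.

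For $t<i<3t$, take independent $\bx,\by$ with law $\rho_{i-1}^M$ and $\bz$ uniform on $\{0,1\}^M$. Put
\begin{equation}\label{eq:couple}
\xi'=\bx+\by+\bz,\qquad\xi''=\bx-\by .
\end{equation}
Up to $O(M2^{-t/2})$ in total variation, each of $\xi',\xi''$ has law $\rho_i^M$, and each of $\xi'+\xi''=2\bx+\bz$ and $\xi'-\xi''=2\by+\bz$ has law $\rho_{i+1}^M$. To the same accuracy, every $\rho_i^M$ is invariant under translation by a coordinate vector $\delta_k$.

\smallskip
\emph{The first gauge.} Let $V_{i,r}$ be $\xi\cdot\bW$, where $\xi$ has law $\rho_i^M$, refined by the values $\ell\cdot\bW$, $\ell\in\cL_r$. Apply Lemma~\ref{lem:ent}(iv) to $A=\xi'\cdot\bW$ and $B=\xi''\cdot\bW$, given these values. Once $\bx\cdot\bW$ and $\bz\cdot\bW$ are revealed, $A+B$ is known and $A$ is a translate of $\by\cdot\bW$. Therefore
$$
h(V_{i+1,r},U^+)+h(V_{i-1,r+1},U^-)\lesssim h(V_{i,r},U)+h(V_{i,r},cU).
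$$
The same holds for $b^jW$. Put
$$
\phi_{i,r}(U)=\frac1J\sum_{0\le j<J}h(b^jV_{i,r},U).
$$
Shifting $j$ shows that $\phi_{i,r}(cU)\lesssim\phi_{i,r}(U)$, so
\begin{equation}\label{eq:phi}
\phi_{i+1,r}(U^+)+\phi_{i-1,r+1}(U^-)\lesssim2\phi_{i,r}(U).
\end{equation}
Define
\begin{equation}\label{eq:gauge}
\phi(U)=\min_{t\le i\le3t,\ 0\le r\le t^2}\left(\frac{10}v\phi_{i,r}(U)+\frac{(i-2t)^2+r}{t^2}\right).
\end{equation}
If $\phi(U)\le1/2$, the minimum is attained with $t<i<3t$ and $r<t^2$. So by~\eqref{eq:phi}, $\phi$ is an $\eta$-gauge with $\eta=4/t^2=(20j_0)^{-2}$.

The values $\ell\cdot\bW$, $\ell\in\cL_r$, have joint entropy at most $3Mv/t$. By~\eqref{eq:indep}, some $\pi_\lambda W_k$ has entropy at least $v-3v/t$ given these values. As $W_k=(\xi+\delta_k)\cdot\bW-\xi\cdot\bW$, we get $H(\pi_\lambda V_{i,r})\ge v/3$. Hence $\phi_{i,r}(U)\ge v/3-H(\pi_\lambda U)$, and
\begin{equation}\label{eq:nontriv}
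\phi(U)\le1/2\quad\Longrightarrow\quad H(\pi_\lambda U)>1 .
\end{equation}

\smallskip
\emph{Proof of} (a). Take $U_0=Y$ and $\psi(U)=H(U)/(100H(Y)+1)$. We have $\phi_{2t,0}(Y)\le v/t$, so Lemma~\ref{lem:var} applies. For the resulting $U$, by~\eqref{eq:nontriv} and Corollary~\ref{cor:gap},
$$
\gamma-\lambda-\Gamma-1\le H(\Sigma_{j_0}U)\le25H(Y)+1 .
$$

\smallskip
\emph{The second gauge.} Consider the variable
$$
\bY_r=(Y_1,\ldots,Y_M)+\sum_{\ell\in\cL_r}z_\ell\,\ell
$$
in $G^M$, where the $Y_k$ are copies of $Y$ and the $z_\ell$ are uniform on $G$, all independent. With $\xi$ of law $\rho_i^M$, put
$$
\psi_{i,r}(U)=\frac1J\sum_{0\le j<J}h(b^jU\xi,\bY_r).
$$
With the vectors~\eqref{eq:couple}, let
$$
\Omega=U_1\xi'+cU_2\xi''+\bY_r=U^+\xi''+U_1(\xi'-\xi'')+\bY_r .
$$
By the chain rule and Lemma~\ref{lem:ent}(ii),
$$
I(U^+;\Omega)+I(U_1;\Omega\mid U^+)\le h(U\xi',\bY_r)+h(cU\xi'',\bY_r).
$$
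The second term on the left is $h(U^-(\xi'-\xi''),\bY_r)$. Adding independent uniform multiples of $\by$ and $\bz$ to $\Omega$ shows that the first is at least $h(U^+\bx,\bY_{r+1})$. Apply this to $b^jU$ and average, to get
$$
\psi_{i-1,r+1}(U^+)+\psi_{i+1,r}(U^-)\lesssim2\psi_{i,r}(U).
$$
So the function $\psi$ formed from the $\psi_{i,r}$ as in~\eqref{eq:gauge} is a $4/t^2$-gauge. Refinement does not increase it.

\smallskip
\emph{Proof of} (b). Take $U_0=(\theta b^jW)^{*M^3}$, where $j$ is uniform on $[0,J)$ and is part of the side information. Then
$$
\phi_{2t,0}(U_0)\le M\gamma/M^3\le v/M,\qquad
\psi_{2t,0}(U_0)\le M\cdot M^3\cdot v/M^5=v/M .
$$
As $M\ge t^4$, Lemma~\ref{lem:var} applies. Let $Z$ be uniform on $q^{\lambda+\Gamma}G$. By~\eqref{eq:nontriv} and Corollary~\ref{cor:gap}, for some $i,r$ we have
$$
\psi_{i,r}(Z)\le\psi_{i,r}(\Sigma_{j_0}U+Z)\lesssim\psi_{i,r}(\Sigma_{j_0}U)\le v/40 .
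$$
The subgroup on which $Z\delta_k$ is uniform lies in the sum of those for $Z\xi$ and $Z(\xi+\delta_k)$. Hence $h(Z\delta_k,\bY_r)\le v/10$ for every $k$. Summing over $k$ gives
$$
Mv/10\ge M(\gamma-\lambda-\Gamma)-H(\bY_r)\ge M(\gamma-\lambda-\Gamma-H(Y))-3t^3\gamma ,
$$
and (b) follows.
\end{proof}

\subsection{From dense sets of exponents to progressions}
The next lemma produces the integer $b$. It combines the sampling idea of Croot and Sisask~\cite{CS} with a pigeonhole argument of Croot, Ruzsa and Schoen~\cite{CRS}.

\begin{lemma}\label{lem:AP}
Fix $0<\kappa<1$ and put $l=2\lceil45/\kappa\rceil$. Let $u$ be a random integer in $(-N,N]$ with $H(u)\ge\log N-T$, where $T\ge1$. Let $W=g^uF$, where $F$ is a variable independent of $u$, and $u$ is added to the side information. Suppose that $1\le m_0\le\cdots\le m_l$ and $\gamma^{2\kappa}m_lT\le\log N$. Then there is an admissible $b$ with $\Gamma\le(\gamma^{2\kappa}m_lT)^2$ such that, for $0\le j<2J$,
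$$
h(b^jW^{*m_0},W^{*m_l})\le4\sum_{k=1}^l\eta_k,\qquad
\eta_k=\frac{m_{k-1}}{m_k}H(W^{*m_k}).
$$
\end{lemma}

\begin{proof}
We have $h(W^{*m_{k-1}},W^{*m_k})\le\eta_k$. Let $k$ be odd, and let $W[\bu]$ be $W^{*m_k}$ conditioned on its vector of exponents being $\bu$. With probability at least $1/2$,
$$
h(W^{*m_{k-1}},W[\bu])+h(W[\bu],W^{*m_{k+1}})\le2(\eta_k+\eta_{k+1}).
$$
By~\eqref{eq:def} such $\bu$ have density $q^{-O(m_lT)}$ in the cube $(-N,N]^{m_k}$. At most $m_k(2N)^{m_k-1}$ lines in the direction $\mathbf1=(1,\ldots,1)$ cover its integer points. So one line contains such points $\bu+x\mathbf1$, $x\in\cE_k$, where $\cE_k$ lies in an interval of $2N$ integers, $\#\cE_k\ge2\delta N$ and $\log(1/\delta)\ll m_lT$. Since $W[\bu+x\mathbf1]=g^xW[\bu]$, we get
\begin{equation}\label{eq:link}
h(g^yW^{*m_{k-1}},W^{*m_{k+1}})\le4(\eta_k+\eta_{k+1})\qquad(y\in\cE_k-\cE_k).
\end{equation}

Put $R=\lceil\gamma^\kappa\rceil$ and $c_{k,i}=q(q-1)iR^{(k-1)/2}$, for odd $k<l$ and $0\le i<R$. Translate the product $\prod_{k,i}\cE_k$ by $d\,(c_{k,i})$, for $0\le d\le D=\lceil(2/\delta)^{Rl}\rceil$. As $\log D\ll\gamma^\kappa m_lT$, all translates lie in a cube of side $4N$, and two of them must meet. Thus for some $1\le d\le D$ we have $dc_{k,i}\in\cE_k-\cE_k$ for all $k,i$.

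Take $b=g^{q(q-1)d}$, so that $\nu_q(b-1)\le\log D+O(1)$. Write $j<2J\le R^{l/2}$ in base $R$ and chain the inequalities~\eqref{eq:link}.
\end{proof}

The variable $F$ comes from the following construction. Let $Y$ be a variable, and let $n$ be a random integer in $[1,N]$ of deficiency at most $T$. Take $n_0$ uniform on $[1,N]$, copies $n_1,n_2,\ldots$ of $n$, copies $Y_1,Y_2,\ldots$ of $Y$, and $z$ uniform on $G$, all independent. Put $u_i=n_i-n_0$.

Given a value $\bu$ of $(u_1,\ldots,u_m)$, let $n_\bu$ and $u$ have the conditional laws of $n_0$ and $u_{m+1}$. Put
$$
F_\bu=\bigl(z\bigm|(g^{u_i}z-Y_i)_{i\le m}\bigr),\qquad W_\bu=-g^uF_\bu,\qquad E_m=\E_\bu H(F_\bu),
$$
where $u$ is side information for $W_\bu$.

\begin{lemma}\label{lem:sift}
We have $H(u)\ge\log N-T$ for every $\bu$, and the mean deficiency of $n_\bu$ is at most $m(T+1)$. For every integer $\xi$,
$$
\E_\bu h(\xi g^{n_\bu},F_\bu)\le m\,h(\xi g^n,Y),\qquad
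\E_\bu h(W_\bu,Y)=E_m-E_{m+1}.
$$
\end{lemma}

\begin{proof}
The first claim holds because $n_{m+1}$ is independent of $(n_0,\bu)$. The $u_i$ are independent given $n_0$, and $I(n_0;u_i)\le T+1$, which gives the second.

Let $A=\xi g^{n_\bu}$. Knowing $A+z$ and all $g^{u_i}z-Y_i$ is the same as knowing $A+z$ and all $g^{u_i}A+Y_i$. Since $A+z$ is independent of $A$ and the $Y_i$, we get $h(A,F_\bu)\le\sum_ih(g^{u_i}A,Y)$. Here $g^{u_i}A$ is $\xi g^{n_i}$ conditioned on $\bu$, which gives the inequality. The last identity expresses in two ways the information about $z$ carried by $g^{u_{m+1}}z-Y_{m+1}$.
\end{proof}

\subsection{Lower bounds for entropy}
Let $0<\eps<1/2$ and write $s=\log N$. A random integer $n\in[1,N]$ is \emph{$\eps$-dense} if
$$
\gamma^{1/2}\le s\le\gamma^{1-\eps}\qquad\text{and}\qquad H(n)\ge s-\gamma^{1/2-\eps}.
$$
The order of $g$ modulo $q^\gamma$ is $\gg q^\gamma$, so $g^n\in G$ then determines $n$.

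\begin{proposition}\label{prop:low}
Fix $\eps$. If $n$ is $\eps$-dense and $h(g^n,Y)\le s\gamma^{-\eps}$, then $H(Y)\ge\gamma^{1-o(1)}$.
\end{proposition}

\begin{proof}
Let $\mu(\eps)$ be the supremum of those $\mu$ for which the hypotheses imply $H(Y)\ge\gamma^\mu$ for all large $\gamma$. This function is nondecreasing, and $\mu(\eps)\ge1/2$ because $H(Y)\ge s/2$. It suffices to prove that it equals $1$ at each point of continuity.

Suppose that $\mu=\mu(\eps)<1$ at such a point. Fix $\kappa$ and $\sigma$ with
$$
0<\sigma<\kappa<\min\{\eps/20,1-\mu\},\qquad\mu(\eps-5\sigma)>\mu-\kappa .
$$
For arbitrarily large $\gamma$ there is an example with $H(Y)\le\gamma^{\mu+\kappa}$. Choose $\gamma'\le\gamma$ to minimise $H(\pi_{\gamma'}Y)-2\gamma^{\mu+\kappa-1}\gamma'$. Comparison with $\gamma$ shows that $\gamma'\ge\gamma/2$. We reduce modulo $q^{\gamma'}$ and rename $\gamma'$ as $\gamma$. The hypotheses persist up to constant factors, and now
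\begin{equation}\label{eq:topY}
H(Y)-H(\pi_\lambda Y)\ll\gamma^{\mu+\kappa-1}(\gamma-\lambda)\qquad(0\le\lambda\le\gamma).
\end{equation}

Let $m\le\gamma^{4\sigma}$. By Lemma~\ref{lem:sift} and Markov's inequality, with probability at least $1/2$ the pair $n_\bu,F_\bu$ satisfies the hypotheses with $\eps-5\sigma$ in place of $\eps$. Hence $\gamma^{\mu-\kappa}/2\le E_m\le\gamma$. So for some such $m$ we have $E_m-E_{m+1}\le\gamma^{-3\sigma}E_m/2$. By averaging there is $\bu$ with
$$H(F_\bu)\ge E_m/2+\gamma^{3\sigma}h(W_\bu,Y).$$
Put $W=W_\bu$ and $\varphi(k)=H(W^{*k})$. Then
$$
\varphi(1)\gg\gamma^{\mu-\kappa},\qquad h(W,Y)\le\gamma^{-3\sigma}\varphi(1).
$$

Let $m_0$ maximise $\varphi(k)/k^{1-\sigma}$ over $k\ge1$, and put $W'=W^{*m_0}$ and $v=\varphi(m_0)/2$. Since $m_0^{1-\sigma}\varphi(1)\le2v\le\gamma$, we have $m_0\le\gamma^2$ and
\begin{equation}\label{eq:WY}
h(W',Y)\le m_0\gamma^{-3\sigma}\varphi(1)\le2\gamma^{-\sigma}v .
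\end{equation}
Thus $\gamma^{\mu-\kappa}\ll v\le H(Y)\ll\gamma^{\mu+\kappa}$, and in fact $m_0\le\gamma^{3\kappa}$. Also $\varphi(km_0)\le2k^{1-\sigma}v$ for all $k$.

Put $M=\lceil t^{6/\sigma}\rceil$ and $m_k=m_0M^{\lceil4/\sigma\rceil^k}$ for $1\le k\le l$. In Lemma~\ref{lem:AP} we then have $\eta_k\le2v/M^3$ and $m_l=m_0t^{O(1)}$. We obtain an admissible $b$ with $\Gamma\le\gamma^{1-\eps}$ such that $Y'=W^{*m_l}$ satisfies
$$
h(b^jW',Y')\ll v/M^3\quad(0\le j<J),\qquad H(Y')\le vt^{O(1)} .
$$
Let $Y''=\sum_{i=0}^{2t}2^i(Y'_{2i}-Y'_{2i+1})$, formed from independent copies of $Y'$. Expanding $\theta$ in binary and using Lemma~\ref{lem:ent}(iv), we get
$$h(\theta b^jW',Y'')\ll tv/M^3.$$
Binary expansion also shows that a linear form in $M$ copies of $W'$, with coefficients of modulus at most $2^{2t}$, has entropy at most $(4t+2)\varphi(Mm_0)\le Mv/t^4$.

Let $\lambda$ be least with $H(\pi_\lambda W')\ge v$. Proposition~\ref{prop:forms}(a), applied to $W'$ and $Y''$, gives
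$$
\gamma-\lambda\le\gamma^{1-\eps}+vt^{O(1)} .
$$
On the other hand,
\begin{align*}
v-1&\le H(W'\mid\pi_\lambda W')\le H\bigl(W'+Y\mid\pi_\lambda(W'+Y)\bigr)\\
&\le h(W',Y)+H(Y)-H(\pi_\lambda Y).
\end{align*}
By~\eqref{eq:topY} and~\eqref{eq:WY}, the right side is $O(\gamma^{\mu+\kappa-\eps})+o(v)=o(v)$, a contradiction.
\end{proof}

With a long progression of multipliers we obtain almost full entropy.

\begin{proposition}\label{prop:top}
Fix $\eps$. There is $\delta>0$ such that the following holds for large $\gamma$. Let $n$ be $\eps$-dense, and suppose that for some integers $\xi_0$ and $1\le\xi_1\le q^{\sqrt\gamma}$ we have
$$
h\bigl((\xi_0+\xi\xi_1)g^n,Y\bigr)\le s\gamma^{-\eps}\qquad(|\xi|\le2^{4t}).
$$
Then $H(Y)\ge\gamma-\gamma^{1-\delta}$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of examples with $\gamma\to\infty$ and $\Delta=\gamma-H(Y)=\gamma^{1-o(1)}$. In Lemma~\ref{lem:sift}, choose $m\le\gamma^{\eps/4}$ with $E_m-E_{m+1}\ll\gamma^{1-\eps/4}$. By Markov's inequality we can fix $\bu$ so that $n_\bu$ is $\eps/2$-dense and, with $X=g^{n_\bu}$,
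\begin{gather*}
h(\xi_0X,F_\bu)+h\bigl((\xi_0+\theta\theta'\xi_1)X,F_\bu\bigr)\le s\gamma^{-\eps/2},\\
h(W_\bu,Y)\le\gamma^{1-\eps/5}.
\end{gather*}

Put $\lambda=\lfloor\Delta/4\rfloor$, $K=\lceil\gamma^{1+\eps/4}/s\rceil$ and $V=X^{*K}$. Then $h(X,V)\le s\gamma^{-\eps/4}$. Proposition~\ref{prop:low}, applied modulo $q^\lambda$ with $\eps/5$, shows that
$$v=H(\pi_\lambda V)/3=\gamma^{1-o(1)}.$$
Put $M=\lceil t^4\gamma/v\rceil=\gamma^{o(1)}$ and, with independent copies of $V$,
$$
W=(\xi_1V_1\mid V_1+\cdots+V_M).
$$
By~\eqref{eq:indep}, $H(\pi_\lambda W)\ge3v-\gamma/M-\log\xi_1\ge v$. The variable $\theta\theta'W$ is a translate of a refinement of $(\xi_0+\theta\theta'\xi_1)V_1+\xi_0(V_2+\cdots+V_M)$. Therefore
$$
h(\theta\theta'W,F_\bu)\le MKs\gamma^{-\eps/2}\le\gamma^{1-\eps/5}.
$$

Apply Lemma~\ref{lem:AP} to $W_\bu=-g^uF_\bu$, with $\kappa=\eps/8$ and $m_k=M^{7k}$. It gives an admissible $b$ with $\Gamma\le\gamma^{1-\eps}$ such that, for $0\le j<2J$,
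\begin{align*}
h(-\theta\theta'b^jg^uW,Y)&\le h(\theta\theta'W,F_\bu)+h(b^jW_\bu,W_\bu^{*m_l})+m_lh(W_\bu,Y)\\
&\ll\gamma/M^7+\gamma^{1-\eps/5+o(1)}=o(v/M^5).
\end{align*}
Proposition~\ref{prop:forms}(b), applied to $-g^uW$ with $u$ as side information, gives $\Delta\le\lambda+\Gamma+v\le\Delta/3+o(\Delta)$, a contradiction.
\end{proof}

\subsection{Sums of dependent variables}
Large values of $S_\gamma$ lead to sums whose terms are dependent. In this subsection we remove the dependence by conditioning.

Put $P=\gamma^{13}$ and $L=\lceil\log^3\gamma\rceil$. Sets $B\subseteq G$ below are symmetric and contain $0$, and $mB$ is the $m$-fold sumset. Since $\#G=q^\gamma$, there is $1\le j\le P$ with
$$\#((j+10)B)\le(1+\gamma^{-10})\#(jB).$$
Let $\beta(B)$ be uniform on $jB$ for the least such $j$, and write $\beta_i=\beta(P^iB)$. Each occurrence of $\beta_i$ is a new independent copy.

Thus $\beta_i$ is symmetric and takes values in $P^{i+1}B$. It also \emph{absorbs} $10P^iB$: if $A-A'$ takes values in $10P^iB$, then replacing $A+\beta_i$ by $A'+\beta_i$ changes its joint law with any other data by at most $\gamma^{-10}$. The same notation with primes refers to a set $B'$.

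\begin{lemma}\label{lem:rel}
Let $V$ be a random element of $G$, and put $d=h(-V,V+\beta_0)$ and $e=h(V,\beta_0)+1$, the two copies of $V$ in $d$ being independent. There is a set $B'\supseteq P^2B$ such that $h(V,\beta_0')\ll Ld+1$ and
$$
\log\#(mB')\le\log\#(mP^{3L}B)+O(e\log3m)\qquad(m\ge1).
$$
\end{lemma}

\begin{proof}
Let $V'$ be an independent copy of $V$ and put $V_i=V-V'+\beta_i$. These variables are symmetric, and independent copies satisfy $h(V_{i-1},V_i)\lesssim2d$. We take $b=1$ and define
\begin{align*}
\phi(U)&=\min_{0\le i\le L}\left(\frac{h(V_{L-i},U)}{Ld+1}+\frac iL\right),\\
\psi(U)&=\min_{0\le i\le L}\left(\frac{h(U,\beta_{L+2+i})}{200e}+\frac iL\right).
\end{align*}
Apply Lemma~\ref{lem:ent}(iv) to the pair $V_i+V_{i-1}$, $\widetilde V_i-V_{i-1}$, where $\widetilde V_i$ is another copy of $V_i$ and the copy of $V_{i-1}$ is shared. This gives
$$
h(V_i,U^+)+h(V_{i-1},U^-)\lesssim2h(V_i,U)+4d .
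$$
The chain rule for $I(U_1,U_2;U_1+\beta_i,U_2+\beta_i)$ gives
$$
h(U^+,\beta_{i+1})+h(U^-,\beta_i)\lesssim2h(U,\beta_i).
$$
So $\phi,\psi$ are $O(1/L)$-gauges, and Lemma~\ref{lem:var} applies with $U_0=V_{L+1}$. We obtain $U$ and $Z=U^{*2^{j_0}}$ with
$$
h(V,U)\ll Ld+1,\qquad h(U,Z)\ll\gamma^{-39},\qquad h(Z,\beta_{2L+2})\ll e .
$$
By Markov's inequality we may fix the side information of $U$ and of $Z$ while keeping these bounds.

Let $Q$ be the set of $x$ for which $x+Z$ and $Z$ are within $\gamma^{-5}$ in total variation. By Pinsker's inequality, $U$ lies in a fixed translate of $Q$ with probability $1-O(\gamma^{-10})$. Put $B_1=P^{2L+3}B$ and $B'=Q+B_1$. Then
$$h(V,\beta_0')\le h(V,U)+h(U,\beta_0')\ll Ld+1.$$

Any random element $A$ of $\gamma^2Q$ has $h(A,Z)\le1$, and hence $h(A,\beta_{2L+2})\ll e$. So a subset of $\gamma^2Q$ whose points give disjoint translates of $B_1$ has at most $q^{O(e)}$ elements. In particular, $q^{O(e)}$ translates of $2B_1$ cover $2Q$.

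We finish with Chang's covering argument~\cite{Cha}. Take a maximal sequence $x_1,\ldots,x_r\in3Q$ whose $2^r$ subset sums give disjoint translates of $Q+B_1$. Then $r\ll\gamma$, so these sums lie in $\gamma^2Q$, and hence $r\ll e$. By maximality, $3Q\subseteq2Q+2B_1+X$, where $X$ is the set of combinations of the $x_i$ with coefficients $0,\pm1$. Thus $mQ\subseteq2Q+2mB_1+mX$, and
$$
\#(mB')\le q^{O(e)}(2m+1)^r\,\#(5mB_1).\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:dep}
Let $\bX=(X_1,\ldots,X_K)$, $K\le\gamma$, be a random vector in $G^K$ all of whose subset sums have entropy at most $E$, where $E\ge1$. There are a discrete random object $\omega$, jointly distributed with $\bX$, and random elements $Y_\omega$ of $G$ such that
$$
I(\bX;\omega)+\E_\omega H(Y_\omega)\le EL^{O(1)},\qquad
\E_\omega h(X_{k,\omega},Y_\omega)\ll1\quad(k\le K).
$$
Here $X_{k,\omega}$ has the law of $X_k$ given $\omega$.
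\end{proposition}

\begin{proof}
We iterate. A stage consists of $\omega$, a set $B$ depending on $\omega$, and an integer $a$. Initially $\omega$ is constant, $B=\{0\}$ and $a=L^3$.

At a given stage, let $\ell_j$, $0\le j\le L^2+3$, be linear forms in $\bX$ with independent coefficients uniform on $[0,P^{a-j})$. Everything is conditional on $\omega$ and on the coefficients, and averaged over them. Put
$$
F_j=\ell_j+\beta_j,\qquad e_j=I(\bX;F_j\mid F_{<j})=h\bigl((\ell_j\mid F_{<j}),\beta_j\bigr).
$$
Initially $e_0\le EL^{O(1)}$, by binary expansion of the coefficients.

For $i<j$ we have
\begin{equation}\label{eq:mono}
e_j\lesssim h\bigl((\ell_i\mid(F_l)_{l<j,\,l\ne i}),\beta_j\bigr)\lesssim e_i .
\end{equation}
Indeed, given $F_i$, absorption allows us to replace $\ell_j$ by $\ell_i+\ell_j$. We then forget $F_i$, and note that the coefficients of $\ell_i+\ell_j$ have the law of those of $\ell_i$, up to $K/P$. The second inequality follows from Lemma~\ref{lem:ent}(i) and absorption.

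Choose $1\le k\le L^2$ such that $e_{k-1},\ldots,e_{k+3}$ lie in an interval of length $O(d)$, where $d=(e_0+1)/L^2$. Let $\omega'$ consist of $\omega$, of $F_{\le k}$ and of the coefficients of $\ell_0,\ldots,\ell_{k+1}$. For each value of $\omega'$, let $V$ have the conditional law of $\ell_{k+1}$. We claim that
\begin{equation}\label{eq:BSG}
\E_{\omega'}h(-V,V+\beta_{k+2})\ll d .
\end{equation}

The proof follows the entropic Balog--Szemer\'edi--Gowers argument of Tao~\cite{Tao}. Condition on $F_{<k}$. Let $\bX^1,\bX^2$ be copies of $\bX$ that are conditionally independent given $F_k$. Put $\Xi=(\bX^1,\bX^2,F_k)$ and
\begin{align*}
\Omega_1&=\bigl(\ell_{k+1}(\bX^i)+\beta_{k+1}\bigr)_{i=1,2},\\
\Omega_2&=\bigl((\ell_k+\ell_{k+1})(\bX^i)+\beta_{k+1}\bigr)_{i=1,2}.
\end{align*}
The argument for~\eqref{eq:mono} gives $I(\Xi;\Omega_i)\lesssim2e_{k-1}$ for $i=1,2$. From $\Omega_1,\Omega_2$ we can compute $F_k$ up to an error absorbed by $\beta_{k+2}$. So, by~\eqref{eq:mono},
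\begin{align*}
I(\Xi;\Omega_1,\Omega_2)&\ge I(F_k;\Omega_1,\Omega_2)+I(\Xi;\Omega_1\mid F_k)\\
&\gtrsim h(\ell_k,\beta_{k+2})+2e_{k+1}\gtrsim3e_{k+2}.
\end{align*}
As $\Omega_1,\Omega_2$ are independent given $\Xi$, it follows that $I(\Omega_1;\Omega_2)\lesssim4e_{k-1}-3e_{k+2}$.

Let $\Delta_i$ be the difference of the two entries of $\Omega_i$. Then $\beta_{k+2}$ absorbs $\Delta_2-\Delta_1$, and so
\begin{align*}
I(\Omega_1;\Omega_2)&\gtrsim h(\Delta_1,\beta_{k+2})\ge\E_{\omega'}\bigl(h(V,\beta_{k+2})+h(-V,V+\beta_{k+2})\bigr)\\
&\gtrsim e_{k+2}+\E_{\omega'}h(-V,V+\beta_{k+2}).
\end{align*}
This proves~\eqref{eq:BSG}.

For each $\omega'$ apply Lemma~\ref{lem:rel} to $V$ and the set $P^{k+2}B$. We get sets $B'\supseteq P^{k+4}B$ with $\E_{\omega'}h(V,\beta_0')\ll Ld+1$.

Next we pass from $\ell_{k+1}$ to $\ell_{k+2}$, whose coefficients are independent of $(\bX,\omega')$. Condition on $\omega'$ and put $\Omega=\ell_{k+1}+\ell_{k+2}+\beta_{k+3}$. By absorption and~\eqref{eq:mono},
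$$
I(F_{k+2};\Omega)=I(\bX;\Omega)-I(\bX;\Omega\mid F_{k+2})\lesssim e_{k+1}-e_{k+3}\ll d .
$$
The variable $\Omega-(\ell_{k+1}+\beta_0')$ equals $F_{k+2}$ up to an error absorbed by $\beta_1'$. Hence
\begin{align*}
h(\ell_{k+2},\beta_1')&\le h(F_{k+2},\beta_1')\lesssim I(F_{k+2};\Omega,\ell_{k+1}+\beta_0')\\
&\le I(F_{k+2};\Omega)+h(\ell_{k+1},\beta_0')\ll Ld+1 .
\end{align*}

The next stage is $(\omega',PB',a-k-2)$. Its value of $e_0$ is $O(e_0/L+1)$. Moreover,
\begin{align*}
I(\bX;\omega')&=I(\bX;\omega)+e_0+\cdots+e_k,\\
\E\log\#(mPB')&\le\E\log\#(mP^{2L^2}B)+O\bigl((e_0+1)\log3mP\bigr).
\end{align*}
After $O(\log\gamma)$ stages we still have $a\ge L^3/2$, and we reach
$$
e_0\ll1,\qquad I(\bX;\omega)+\E\log\#(2PB)\le EL^{O(1)}.
$$
Take $Y_\omega=\beta_0^{*2}$. Write $X_k=(\ell_0+X_k)-\ell_0$, where the two forms have almost the same law of coefficients. Lemma~\ref{lem:ent}(iv) gives $\E_\omega h(X_{k,\omega},Y_\omega)\lesssim2e_0$.
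\end{proof}

\subsection{Large values of exponential sums}
Put $N_1=q^{\lceil\sqrt\gamma\rceil}$.

\begin{proposition}\label{prop:large}
Fix $0<\eps,\kappa<1/4$. For large $\gamma$, the number of $a\in G$ with
$$
|S_\gamma(a;N_1)|\ge N_1q^{-\gamma^{1/2-\eps}}
$$
is at most $q^{\gamma-\gamma^{1-\kappa}}$.
\end{proposition}

\begin{proof}
Suppose not. Put $E=\gamma^{1-\kappa}$ and $K=\lfloor E\gamma^{\eps-1/2}\rfloor$. Let $p(z)$ be the probability that $g^{n_1}+\cdots+g^{n_K}=z$, for independent uniform $n_k\in[1,N_1]$. By Parseval's identity, $\sum_zp(z)^2\ge q^{-3E}$. So the set of $z$ with $p(z)\ge q^{-3E}/2$ has at most $2q^{3E}$ elements and probability at least $q^{-3E}/2$.

Condition on the sum lying in this set. The sum now has entropy at most $3E+1$, and $(n_1,\ldots,n_K)$ has deficiency at most $3E+1$. The deficiency bounds the mutual information between any two complementary groups of coordinates. Hence every subset sum of $\bX=(g^{n_1},\ldots,g^{n_K})$ has entropy at most $6E+2$.

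Apply Proposition~\ref{prop:dep}. Since $\bX$ determines the $n_k$, their mean deficiencies given $\omega$ add up to at most $EL^{O(1)}$. By averaging and Markov's inequality there are $k$ and $\omega$ such that $n_k$ given $\omega$ is $\eps/2$-dense,
$$
h(X_{k,\omega},Y_\omega)\ll1\qquad\text{and}\qquad H(Y_\omega)\le\gamma^{1-\kappa+o(1)}.
$$
This contradicts Proposition~\ref{prop:low}.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Theorem~\ref{thm:main}}
By reducing $\eps$ and splitting the sums into blocks, we may assume that
$$
\eps<1/10,\qquad N=q^s,\qquad s=\lfloor\gamma^{1/2+\eps}\rfloor .
$$
The constant $C$ is chosen at the end. Suppose that the theorem fails for arbitrarily large $\gamma$. The implied constants below do not depend on $C$, once $\gamma$ is large in terms of $C$.

Put $\cP=\cU_w\times[1,N]$, and $x(p)=ug^n$ for $p=(u,n)\in\cP$. Since $S_\gamma(ag^if^j;N)=S_\gamma(af^j;N)+O(i)$, the mean $\alpha'$ of $|S_\gamma(au;N)|/N$ over $u\in\cU_w$ is at least $\alpha-o(1)$. For suitable unimodular $c_u$ and every $m\le N_1$,
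$$
\frac1{\#\cP}\sum_{p=(u,n)\in\cP}c_u\,\e\bigl(ax(p)g^m/q^\gamma\bigr)=\alpha'+O(N_1/N).
$$
Raise this to the power $K_0=\lfloor\gamma^{1/2-\eps/2}\rfloor$ and average over $m$. It follows that, for independent uniform $p_i\in\cP$, the sum $x(p_1)+\cdots+x(p_{K_0})$ lies in
$$
\cS=\{z\in G:\ |S_\gamma(az;N_1)|\ge(\alpha/3)^{K_0}N_1\}
$$
with probability at least $(\alpha/3)^{K_0}$. By Proposition~\ref{prop:large},
$$
\log\#\cS\le\gamma-\gamma^{1-o(1)} .
$$

Condition on this event. The $p_i$ become exchangeable, with total deficiency $O(K_0)$. We restore independence by the pinning argument, see~\cite{Mon}. The numbers
$$D_r=\log\#\cP-H(p_{r+1}\mid p_1,\ldots,p_r)$$
are nonnegative and nondecreasing, with sum $O(K_0)$. So $D_r\ll1$ for $r\le K_0/2$. Put $K=\lfloor\gamma^{1/2-9\eps/10}\rfloor$, and choose $r\le K_0/2-K$ with $D_{r+K}-D_r\ll K/K_0$.

Given $p_1,\ldots,p_r$, let $\nu$ be the law of $p_{r+1}$, and consider the block $(p_{r+1},\ldots,p_{r+K})$. Its mean relative entropy with respect to $\nu^K$ is $\sum_{i<K}(D_{r+i}-D_r)$. By Markov's inequality we can fix $p_1,\ldots,p_r$ so that:
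\begin{itemize}
\item $\nu$ has deficiency $O(1)$;
\item the block has relative entropy $O(K^2/K_0)$ with respect to $\nu^K$;
\item the block has mutual information $O(K_0)$ with the later $p_i$.
\end{itemize}
By the third property, the sum of $x(p_i)$ over the block has entropy at most $\log\#\cS+O(K_0)$.

Marton's inequality~\cite{Mar} states that a random $K$-tuple with relative entropy $D$ with respect to a product law can be coupled with a sample from that law so that on average $O(\sqrt{KD})$ coordinates differ. Let $x=x(p)$, where $p$ has law $\nu$, and put $Y=x^{*K}$. Listing the differing coordinates and their values, we obtain
\begin{equation}\label{eq:Ysmall}
H(Y)\le\log\#\cS+O\bigl(K_0+sK\sqrt{K/K_0}\bigr)\le\gamma-\gamma^{1-o(1)},
\end{equation}
since the error term is $O(\gamma^{1-\eps/10})$.

Now put $Q=\lfloor\gamma^{\eps/40}\rfloor$ and $Y_0=x^{*\lfloor K/Q\rfloor}$. Then
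$$
h(x,Y_0)\ll\gamma Q/K\ll s\gamma^{-3\eps/40}.
$$
Let $\cE$ be the set of $p$ with $\nu(p)\ge1/(2\#\cP)$. By~\eqref{eq:def}, $\#\cE\ge2c\,\#\cP$, where $c>0$ depends only on $\alpha$ and $q$. For $\cJ\subseteq\cU_w$, put
$$
\cE_\cJ=\{n\le N:\ \{u:(u,n)\in\cE\}=\cJ\},
$$
and let $n_\cJ$ be uniform on this set if it is nonempty. We can write $\nu$ as a mixture in which the uniform law on $\{u\}\times\cE_\cJ$ has weight $\#\cE_\cJ/(2\#\cP)$, for each $\cJ$ and $u\in\cJ$. Hence, by refinement,
$$
\sum_\cJ\frac{\#\cE_\cJ}N\sum_{u\in\cJ}h(ug^{n_\cJ},Y_0)\le2w^2h(x,Y_0).
$$
The sets $\cE_\cJ$ with $\#\cJ\ge cw^2$ and $\#\cE_\cJ\ge c2^{-w^2-1}N$ together contain at least $cN/2$ integers. So for one of them, $n=n_\cJ$ has deficiency $O(w^2)$ and
$$
h(ug^n,Y_0)\ll w^2s\gamma^{-3\eps/40}\qquad(u\in\cJ).
$$

Finally, choose $C$ by Lemma~\ref{lem:cover}, with this $c$, with $\kappa=\eps/40$, and with an absolute $A$ such that $2^{4t}\le\gamma^A$. Each $\xi_0+\xi\xi_1$ with $|\xi|\le2^{4t}$ is a sum of at most $Q$ elements of $\cJ$, and $Y$ has $Y_0^{*Q}$ as an independent summand. By Lemma~\ref{lem:ent}(iv),
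$$
h\bigl((\xi_0+\xi\xi_1)g^n,Y\bigr)\ll Qw^2s\gamma^{-3\eps/40}=o(s\gamma^{-\eps/25}).
$$
Proposition~\ref{prop:top}, with $\eps/25$ in place of $\eps$, gives $H(Y)\ge\gamma-\gamma^{1-\delta}$ for a fixed $\delta>0$. This contradicts~\eqref{eq:Ysmall}. \qed

\subsection{Proof of Theorem~\ref{thm:dig}}
Let $M_n$ denote $g^n-1$ or $g^n$. The string $\sigma$ occupies positions $r,\ldots,r-k+1$ of $M_n$ exactly when the fractional part of $M_n/q^{r+1}$ lies in a certain interval of length $q^{-k}$.

For a fixed integer $a\ne0$ put $z_{n,r}=\e(aM_n/q^r)$. After cancelling the power of $q$ in $a$, Corollary~\ref{cor:avg} gives
\begin{equation}\label{eq:Weyl}
\sum_{r\le R}\Bigl|\sum_{n\le N}z_{n,r}\Bigr|=o(RN).
\end{equation}
The Erd\H{o}s--Tur\'an inequality now yields the statement about $A_r$.

For $B_n$, fix an integer $D\ge1$. Shifting $r$ and using the Cauchy--Schwarz inequality, we get
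$$
\frac1N\sum_{n\le N}\Bigl|\frac1R\sum_{r\le R}z_{n,r}\Bigr|^2
\le\frac1{RN}\sum_{r\le R}\sum_{n\le N}\Bigl|\frac1D\sum_{j=0}^{D-1}z_{n,r+j}\Bigr|^2+O(D/R).
$$
For $j>i$ we have $z_{n,r+j}\overline{z_{n,r+i}}=\e(a(1-q^{j-i})M_n/q^{r+j})$. By~\eqref{eq:Weyl}, applied with $a(1-q^{j-i})$ in place of $a$, the right side is $1/D+o(1)$. As $D$ is arbitrary, the left side is $o(1)$. Another application of the Erd\H{o}s--Tur\'an inequality gives the statement about $B_n$.

For decimal digits, note that $2^n/10^r=2^{n-r}/5^r$ and $R=o(N)$. So Corollary~\ref{cor:avg} with $g=2$ and $q=5$ gives~\eqref{eq:Weyl} with denominators $10^r$, and the rest of the argument is unchanged. \qed

\end{document}
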